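\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\centerline{\bf Monotone Potentials and the Dry Ten Martini Problem}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study one dimensional Schr\"odinger operators whose potential is a bounded
monotone function sampled along an irrational rotation. The class contains the
sawtooth potential and the Sturmian models of quasicrystals. Our question is
the Dry Ten Martini problem: are all the gaps permitted by gap labelling open?
We treat the jump of the sampling function as a dislocation and the phase as a
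homotopy parameter, prescribe how many times a solution winds, and solve for
the energy. We prove that gap number $k$ is open unless the sampling function
is a step function with at most $|k|$ values whose jumps lie at certain
exceptional points. For every nonconstant monotone function that is continuous
on its period interval, this solves the problem at all couplings and all
irrational frequencies, and each gap contains exactly one defect eigenvalue.
The proof also applies to Kronig--Penney models. An example shows that the
exception is real.
\end{abstract}

\section{Introduction}

Quasiperiodic media model electrons in quasicrystals and in magnetic fields,
and they can be built as layered optical structures. Their spectra tend to have
infinitely many gaps. The gap labelling theorem \cite{JM,Be} confines the
integrated density of states on a gap to a countable set of labels, but does
not say whether a given label occurs. Deciding whether all of them occur is the
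Dry Ten Martini problem. For the almost Mathieu operator the Cantor structure
of the spectrum was established by Avila and Jitomirskaya \cite{AJ}, and the
opening of all gaps at noncritical coupling by Avila, You and Zhou \cite{AYZ}.

A second much studied class of potentials comes from sampling functions that
are monotone on their period. It includes the Maryland model, which is
unbounded and has no gaps at all \cite{Si}. It also includes the Sturmian and
circle map potentials, where the function takes two values, and the sawtooth
$f(\theta)=\lambda\theta$. Jitomirskaya and Kachkovskiy \cite{JK} proved
localization for Lipschitz monotone potentials. Less is known about the gaps.
The results nearest to ours are these.
\begin{itemize}
\item[i] For Sturmian potentials all gaps are open. This is a theorem of Band,
Beckus and Loewy \cite{BBL}, which followed work of Raymond \cite{Ra} at large
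coupling and of Damanik, Gorodetski and Yessen \cite{DGY} on the Fibonacci case.
\item[ii] Kachkovskiy, Parnovski and Shterenberg \cite{KPS} obtained Cantor
spectrum for a class of sawtooth-like potentials. They deduce it from a stable
form of Anderson localization, so the argument applies where such localization
is known.
\item[iii] Damanik and Lenz \cite{DL} obtained Cantor spectrum, of measure
zero, for circle map potentials with almost every choice of parameters.
\end{itemize}
For the sawtooth itself we know of no earlier proof that all gaps are open, or
even that the spectrum is a Cantor set, at every coupling and frequency.

Throughout, $\alpha$ is irrational and $f:[0,1)\to\RM$ is bounded,
nondecreasing, right continuous and not constant. We extend $f$ with period
one, so it drops at each integer. Nonincreasing functions reduce to this case
by $(\theta,\alpha)\mapsto(-\theta,-\alpha)$. We consider the two families
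\begin{align}
(H_\theta u)_n&=-u_{n+1}-u_{n-1}+f(\theta+n\alpha)u_n
&&\text{on }\ell^2(\ZM),\label{D}\\
H_\theta&=-\frac{d^2}{dt^2}+q(t)+\sum_{n\in\ZM}f(\theta+n\alpha)\delta(t-n)
&&\text{on }L^2(\RM),\label{K}
\end{align}
where $q$ is real, bounded and of period one. The sign of the hopping terms in
\eqref{D} can be reversed by $u_n\mapsto(-1)^nu_n$.

Our argument shares the use of monotone rotation with the work of
Bronski and Rapti \cite{BR} on a dislocation
in a periodic medium. They deform the defect, observe that solutions rotate in
one direction only, and so turn a winding number into a count of eigenvalues.
A high gap receives exactly one eigenvalue unless two Dirichlet spectra nearly
coincide, which is an arithmetic condition. Here the drop of $f$ is the
dislocation and $\theta$ is the deformation parameter. The rotation is monotone
except at the drop, and the Dirichlet direction does not feel the drop. We
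exploit this by fixing the winding number and looking
for the energy.

We proceed in three steps. First we construct, for each label, an energy and a
monotone invariant family of Pr\"uffer angles that crosses the Dirichlet
direction at the drop. Next we show that the gap is open if this family
attracts its neighbors. Last we use the rational approximants of $\alpha$ to
show that it does attract, unless $f$ is a very special step function. In
particular \emph{if $f$ takes infinitely many values, then every gap with a
label $j-k\alpha$, $k\neq0$, is open and the spectrum is a Cantor set.} No
regularity of $f$, Diophantine condition or positivity of the Lyapunov exponent
is assumed. The same conclusion holds for all but countably many step functions
with given values. It also holds for Sturmian potentials, so (i) is recovered
as a special case. The full statement is Theorem \ref{main}.

\section{Preliminaries}

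We first recall the standard facts that we need, and then record the
monotonicity on which the argument rests.

\subsection{Basic Definitions and Equations}

The following holds for ergodic families in one dimension \cite{PF,DF}. The
integrated density of states $N(E)$ is continuous and nondecreasing. Its points
of increase form the spectrum $\Sigma$ of $H_\theta$ for almost every $\theta$.
Since $f$ is right continuous, each $H_\theta$ is a strong resolvent limit of
translates of any other, so $\Sigma$ is the spectrum for every $\theta$.

A \emph{label} is a number
\[
\nu=j-k\alpha,\qquad j,k\in\ZM,\quad k\neq0,
\]
with $0<\nu<1$ in the case \eqref{D} and $\nu>0$ in the case \eqref{K}. We call
$k$ the gap number. The gap $\nu$ is \emph{closed} if $\{E: N(E)=\nu\}$ is a
point. Otherwise it is \emph{open}, and the interior $\mathcal G_\nu$ of this
set is a component of $\RM\setminus\Sigma$. If all discontinuities of $f$ lie
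in $\ZM+\alpha\ZM$, then $f$ defines a continuous function on the Sturmian
shift of slope $\alpha$. In that case the gap labelling theorem \cite{Be}
states that every bounded gap of \eqref{D} is one of the $\mathcal G_\nu$.

Reflection in the origin replaces $\alpha$ by $-\alpha$ and $q(t)$ by $q(-t)$.
It preserves $N$ and changes the sign of the gap number. \emph{We therefore
take $k>0$ in all proofs.}

The state of a real solution of $H_\theta u=Eu$ at the site $n$ is the vector
$(u,p)=(u_n,-u_{n-1})$, or $(u(n),u'(n-0))$ in the case \eqref{K}. Its Pr\"ufer
angle $\xi$ is defined modulo one by
\[
p/u=-\cot\pi\xi .
\]
Thus $\xi$ is an integer exactly when $u$ vanishes. Let $S_v:\RM\to\RM$ be the
lift of $p/u\mapsto p/u+v$ that fixes the integers. One step along the lattice
acts on angles by
\[
F_\theta=R_E\circ S_{f(\theta)} .
\]
For \eqref{D} we have $R_E=S_{-E}-\frac12$. For \eqref{K}, $R_E$ is the time
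one map of
\[
\pi\dot\xi=(q(t)-E)\sin^2\pi\xi-\cos^2\pi\xi .
\]
These maps are increasing diffeomorphisms that commute with
$\xi\mapsto\xi+1$. Write
$F^n_\theta=F_{\theta+(n-1)\alpha}\circ\dots\circ F_\theta$. The angle loses
one unit at each sign change of $u$, so Sturm's oscillation theorem gives
\begin{equation}\label{rot}
\lim_{n\to\infty}\frac1nF^n_\theta(\xi)=-N(E)
\end{equation}
for almost every $\theta$ and all $\xi$. Suppose a solution has angle $\xi$ at
the site $0$, and let $r_n$ be the length of its state vector at the site $n$.
As the transfer matrices have determinant one,
\begin{equation}\label{der}
(F^n_\theta)'(\xi)=r_0^2/r_n^2 .
\end{equation}

We also use the Denjoy--Koksma inequality \cite{He}. If $\phi$ has bounded
variation on $\RM/\ZM$ and $Q$ is the denominator of a continued fraction
convergent of $\alpha$, then for all $\theta$
\begin{equation}\label{DK}
\Big|\sum_{n=0}^{Q-1}\phi(\theta+n\alpha)-Q\int_0^1\phi\Big|\le\Var\phi .
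\end{equation}
The Birkhoff averages of such a $\phi$ converge uniformly to its mean, since
$\phi$ is Riemann integrable.

\subsection{Preliminary lemmas}

The first lemma says that solutions rotate monotonically, both in the phase and
in the energy. Below $c$ and $C$ denote positive constants.

\begin{lemma}\label{basic}
Let $E$ range over a compact interval. Then $c\le F_\theta'\le C$, and for
$\xi_1<\xi_2$ and $\xi\in[\xi_1,\xi_2]$
\begin{equation}\label{dist}
\Big|\log\frac{F_\theta(\xi_2)-F_\theta(\xi_1)}{\xi_2-\xi_1}
-\log F_\theta'(\xi)\Big|\le C(\xi_2-\xi_1).
\end{equation}
For $0\le\theta_1<\theta_2<1$ and all $\xi$,
\begin{equation}\label{mono}
F_{\theta_2}(\xi)-F_{\theta_1}(\xi)\ge
c\,\big(f(\theta_2)-f(\theta_1)\big)\dist(\xi,\ZM)^2 .
\end{equation}
A composition of two or more of the maps $F_\theta$ is strictly decreasing in
$E$.
\end{lemma}

\begin{proof}
The maps $R_E\circ S_v$ form a compact family of smooth diffeomorphisms when
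$E$ and $v$ are bounded. This gives the bounds on $F_\theta'$, and \eqref{dist}
follows from the mean value theorem. Next,
\[
\partial_vS_v(\xi)=\pi^{-1}\sin^2(\pi S_v(\xi)).
\]
Since $S_v$ fixes the integers, $\dist(S_v(\xi),\ZM)\ge c\dist(\xi,\ZM)$.
Integrating in $v$ and applying $R_E$ proves \eqref{mono}. In the case
\eqref{K}, $R_E(\xi)$ is strictly decreasing in $E$ by Sturm comparison. In the
case \eqref{D} this is so unless $\xi$ is an integer, and then $R_E(\xi)$ is a
half integer independent of $E$. Hence two steps suffice.
\end{proof}

At an integer phase the map $F_\theta$ drops along with $f$. The following
class of functions is designed so that the drop does no harm.

\begin{definition}
A \emph{profile} of degree $k$ is a nondecreasing, right continuous function
$x:\RM\to\RM$ with
\[
x(\theta+1)=x(\theta)+k,\qquad 0\le x(\theta)\le k\ \text{ for }0\le\theta<1 .
\]
The set of these profiles is denoted $\mathcal X_k$.
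\end{definition}

\begin{lemma}\label{pin}
If $x\in\mathcal X_k$ and $\theta_1<\theta_2$, then
\[
F_{\theta_2}(x(\theta_2))-F_{\theta_1}(x(\theta_1))
\ge c\,\big(x(\theta_2)-x(\theta_1)\big).
\]
\end{lemma}

\begin{proof}
If both points lie in one interval $[i,i+1)$, $i\in\ZM$, then
$F_{\theta_2}\ge F_{\theta_1}$ and the claim follows from $F'_{\theta_1}\ge c$.
Suppose that $i-1\le\theta_1<i\le\theta_2<i+1$. Then
$x(\theta_1)\le ik\le x(\theta_2)$. Because every $S_v$ fixes $ik$,
\[
F_{\theta_1}(ik)=R_E(ik)=F_{\theta_2}(ik).
\]
We add the inequalities
\[
F_{\theta_2}(x(\theta_2))-R_E(ik)\ge c\,(x(\theta_2)-ik),\qquad
R_E(ik)-F_{\theta_1}(x(\theta_1))\ge c\,(ik-x(\theta_1)).
\]
The general case follows by inserting intermediate points.
\end{proof}

\section{Opening the Gaps}

Fix a label $\nu=j-k\alpha$. We call a profile $x\in\mathcal X_k$
\emph{invariant} at the energy $E$ if
\begin{equation}\label{inv}
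F_\theta(x(\theta))=x(\theta+\alpha)-j\qquad\text{for all }\theta .
\end{equation}
By \eqref{rot} this forces $N(E)=\nu$. Such a function resembles the hull
function of Aubry--Mather theory \cite{Ma}. Monotonicity in the phase is also
the theme of \cite{AK}, where the cocycles are continuous.

\begin{proposition}\label{exist}
For every label there are an energy $E$ and a profile that is invariant at $E$.
Every invariant profile is strictly increasing.
\end{proposition}

\begin{proof}
Choose $E_-<E_+$ with $N(E_-)<\nu<N(E_+)$. As a subset of $L^1(0,1)$, the set
$\mathcal X_k$ is convex, and it is compact by Helly's selection theorem. For
$(x,E)\in\mathcal X_k\times[E_-,E_+]$ put
\[
y(\theta)=F_{\theta-\alpha}(x(\theta-\alpha))+j .
\]
This function is right continuous and satisfies $y(\theta+1)=y(\theta)+k$. By
Lemma \ref{pin} it is nondecreasing on all of $\RM$. Let $\hat y$ be the
profile that equals $\min(\max(y,0),k)$ on $[0,1)$. Let $\hat E$ be the point
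of $[E_-,E_+]$ nearest to
\[
E+\int_0^1(y-\hat y)\,d\theta .
\]
The map $(x,E)\mapsto(\hat y,\hat E)$ is continuous, because $F_\theta(\xi)$ is
Lipschitz in $\xi$ and continuous in $E$, uniformly in $\theta$. By Schauder's
theorem it has a fixed point $(x,E)$.

On $[0,1)$ we have $y(0)\le y\le y(0)+k$. So $y$ cannot take both a negative
value and a value above $k$ there, and the periodic function $y-x=y-\hat y$
does not change sign. If its integral is zero, then $y=x$ by right continuity,
which is \eqref{inv}. If the integral is positive, then $E=E_+$ and $y\ge x$.
Iteration gives
\[
F^n_\theta(x(\theta))\ge x(\theta+n\alpha)-nj ,
\]
so $N(E_+)\le\nu$ by \eqref{rot}, a contradiction. A negative integral gives
$E=E_-$ and $N(E_-)\ge\nu$, again a contradiction.

Suppose that an invariant profile is constant on an open interval $I$. By
\eqref{inv} and Lemma \ref{pin} it is constant on $I-\alpha$, and hence on each
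interval $I-n\alpha+i$ with $n\ge0$ and $i\in\ZM$. These intervals cover $\RM$,
so $x$ is constant. This is impossible for $k>0$.
\end{proof}

Now let $x$ be invariant at $E$, and define
\[
\phi(\theta)=\log F_\theta'(x(\theta)),\qquad L=\int_0^1\phi(\theta)\,d\theta .
\]
The function $\phi$ has period one. It is a smooth function of $f(\theta)$ and
$x(\theta)$, so it has bounded variation. The sign of $L$ tells us whether the
profile attracts nearby angles.

\begin{lemma}\label{attract}
If $L<0$, then the gap $\nu$ is open and $E\in\mathcal G_\nu$.
\end{lemma}

\begin{proof}
By the chain rule and uniform convergence of the Birkhoff averages, there is an
$n$ with $(F^n_\theta)'(x(\theta))\le\frac14$ for all $\theta$. The second
derivative of $F_\theta^n$ is bounded uniformly in $\theta$. So for some
$\eta>0$ and all $\theta$, the map $F^n_\theta$ sends
$[x(\theta)-\eta,x(\theta)+\eta]$ to within $\eta/2$ of
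$x(\theta+n\alpha)-nj$. At all energies close enough to $E$ it still sends this
interval to within $\eta$ of the same point. Iterating and using \eqref{rot},
we find $N=\nu$ on a neighborhood of $E$.
\end{proof}

It remains to see what happens when $L\ge0$. The next two lemmas pull in
opposite directions. The first, a version of Denjoy's argument against
wandering intervals, forbids jumps of $x$. The second shows that without jumps
there is almost no room for $f$ to increase. We write
\[
J(\theta)=x(\theta)-x(\theta-0).
\]
This function has period one, and its values over one period sum to at most
$k$.

\begin{lemma}\label{denjoy}
If $L\ge0$, then $x$ is continuous.
\end{lemma}

\begin{proof}
Suppose that $J(\theta_0)>0$. Lemma \ref{pin} and \eqref{inv} give
$J(\theta+\alpha)\ge cJ(\theta)$, so $x$ jumps along the whole forward orbit of
$\theta_0$. This orbit meets $\ZM$ at most once. Moving $\theta_0$ forward, we
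may assume that it does not meet $\ZM$. For $\theta\notin\ZM$ we have
$f(\theta-0)\le f(\theta)$, and therefore by \eqref{dist}
\begin{equation}\label{jump}
J(\theta+\alpha)\ge F_\theta(x(\theta))-F_\theta(x(\theta-0))
\ge J(\theta)\,e^{\phi(\theta)-CJ(\theta)} .
\end{equation}
The points $\theta_0+n\alpha$ are distinct modulo one, so
$\sum_nJ(\theta_0+n\alpha)\le k$. Multiplying the inequalities \eqref{jump} and
using \eqref{DK}, we get
\[
J(\theta_0+Q\alpha)\ge J(\theta_0)\,e^{QL-\Var\phi-Ck}
\]
for each of the infinitely many denominators $Q$. As $L\ge0$, this contradicts
the convergence of the sum.
\end{proof}

A continuous invariant profile is a homeomorphism of $\RM$. It has $x(0)=0$,
since $x(-0)\le0\le x(0)$. The points $\beta_i=x^{-1}(i)$, $i\in\ZM$, are the
phases at which the corresponding solution vanishes at the origin. There are
exactly $k$ of them in a period:
\[
0=\beta_0<\beta_1<\dots<\beta_k=1 .
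\]

\begin{lemma}\label{flat}
If $L\ge0$, then $f$ is constant on each interval $[\beta_i,\beta_{i+1})$.
\end{lemma}

\begin{proof}
Otherwise, by right continuity, there are $0\le i<k$ and
$\beta_i<a<b<\beta_{i+1}$ with $f(a)<f(b)$. For small $\epsilon>0$ let
\[
w(\theta)=x(\theta+\epsilon)-x(\theta).
\]
This function is positive, continuous and periodic, and $\int_0^1w=k\epsilon$.
For $0\le\theta<1-\epsilon$ we use \eqref{inv} to write
$w(\theta+\alpha)=A(\theta)+g(\theta)$, where
\begin{align*}
A(\theta)&=F_\theta(x(\theta+\epsilon))-F_\theta(x(\theta))>0,\\
g(\theta)&=F_{\theta+\epsilon}(x(\theta+\epsilon))-F_\theta(x(\theta+\epsilon))\ge0 .
\end{align*}
By \eqref{dist} and the inequality $-\log(1-s)\ge s$,
\[
\log\frac{w(\theta+\alpha)}{w(\theta)}
=\log\frac{A(\theta)}{w(\theta)}
-\log\Big(1-\frac{g(\theta)}{w(\theta+\alpha)}\Big)
\ge\phi(\theta)-Cw(\theta)+\frac{g(\theta)}{\max w}.
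\]
For $1-\epsilon\le\theta<1$, Lemma \ref{pin} bounds the left side below by
$\log c$, and hence by $\phi(\theta)-C$. The left side has integral zero over a
period. It follows that
\begin{equation}\label{balance}
0\ge L-C_1\epsilon+\frac1{\max w}\int_a^bg\,d\theta ,
\end{equation}
with $C_1$ independent of $\epsilon$.

For $\theta\in[a,b]$ and small $\epsilon$, the value $x(\theta+\epsilon)$ stays
a fixed distance from the integers. So \eqref{mono} gives
\[
\int_a^bg\,d\theta\ge c\int_a^b\big(f(\theta+\epsilon)-f(\theta)\big)d\theta
\ge c\,\epsilon\,\big(f(b)-f(a+\epsilon)\big)\ge c_1\epsilon ,
\]
with $c_1>0$ independent of small $\epsilon$. Since $L\ge0$, \eqref{balance}
implies $\max w\ge c_1/C_1$. But $x$ is uniformly continuous, so $\max w\to0$
as $\epsilon\to0$.
\end{proof}

\begin{definition}
We call $f$ \emph{exceptional} for the label $\nu$ if at some energy there is a
continuous invariant profile $x$ such that $f$ is constant on each interval
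$[x^{-1}(i),x^{-1}(i+1))$, $i\in\ZM$. For $k<0$ the definition is applied after
reflection.
\end{definition}

\begin{theorem}\label{dich}
If $f$ is not exceptional for $\nu$, then every invariant profile has $L<0$,
and the gap $\nu$ is open.
\end{theorem}

\begin{proof}
An invariant profile with $L\ge0$ would make $f$ exceptional, by Lemmas
\ref{denjoy} and \ref{flat}. An invariant profile exists by Proposition
\ref{exist}, and Lemma \ref{attract} applies to it.
\end{proof}

\begin{remark}
The gap is opened by $L$ being negative at a single energy inside it. Nothing
is asked of the Lyapunov exponent on the spectrum, which for Sturmian
potentials is identically zero. The Maryland model shows that the boundedness
of $f$ cannot simply be dropped.
\end{remark}

\subsection{Exceptional gaps}

In an exceptional case the potential at a site is determined by the Pr\"ufer
angle there, and the dynamics reduces to a single circle map. Maps of this
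kind, with two pieces, were studied by Lagarias and Rains \cite{LR}. The
reduction makes the exceptions very rigid.

\begin{lemma}\label{rigid}
Fix $\alpha$, the background $q$, a label $\nu$, and numbers
$v_0\le\dots\le v_{k-1}$. There is at most one $f$ that is exceptional for
$\nu$ and equals $v_i$ on $[\beta_i,\beta_{i+1})$ for $0\le i<k$.
\end{lemma}

\begin{proof}
Extend $v_i$ periodically in $i$ and put
\[
\Psi_E(\xi)=R_E(S_{v_i}(\xi))+j\qquad\text{for }i\le\xi\le i+1 .
\]
This is an increasing homeomorphism that commutes with $\xi\mapsto\xi+k$. For
an exceptional $f$, equation \eqref{inv} reads
$\Psi_E(x(\theta))=x(\theta+\alpha)$, so $\Psi_E^n(0)/n\to k\alpha$.

Let $E'>E$. As in Lemma \ref{basic}, $\Psi_{E'}^2<\Psi_E^2$ everywhere. By
compactness there is $\eta>0$ with
$\Psi_{E'}^2(x(\theta))\le x(\theta+2\alpha-\eta)$ for all $\theta$. Hence
$\lim\Psi_{E'}^n(0)/n<k\alpha$. Thus two exceptional functions with the given
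data have the same energy. The formula $x(n\alpha+i)=\Psi_E^n(0)+ik$ then
determines $x$ on a dense set. So $x$, the points $\beta_i$, and $f$ are
determined.
\end{proof}

We can now prove the main result. Let $H^D$ be the operator $H_0$ with a
Dirichlet condition at the origin, which is the site where $f$ drops. It is the
direct sum of a left and a right half-line operator. By a Cantor set we mean a
closed set with empty interior and no isolated points.

\begin{theorem}\label{main}
Let $\alpha$ be any irrational number, and let $f$ be any bounded,
nondecreasing, right continuous and nonconstant function on $[0,1)$. The
following hold for both \eqref{D} and \eqref{K}, except where stated.
\begin{itemize}
\item[(a)] If $f$ takes more than $|k|$ values, then every gap with gap number
$k$ is open. If $f$ takes infinitely many values, every label is that of an
open gap.
\item[(b)] Suppose that two discontinuities of $f$ differ by $n\alpha$ modulo
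one. If $n=1$, every label is that of an open gap. If $n\ge2$, at most $n-1$
gaps of \eqref{D} are closed.
\item[(c)] Among the step functions $f$ with a given finite set of values, only
countably many have a closed gap.
\item[(d)] If $f$ is continuous on $[0,1)$, then each $\mathcal G_\nu$ contains
exactly one eigenvalue of $H^D$. It is simple. Its eigenfunction lives on the
left half-line if $k>0$ and on the right half-line if $k<0$. For \eqref{D} the
values of $N$ on the bounded gaps are exactly the points of
$(\ZM+\alpha\ZM)\cap(0,1)$.
\end{itemize}
Whenever only finitely many gaps are closed, $\Sigma$ is a Cantor set.
\end{theorem}

\begin{proof}
(a) An exceptional $f$ takes at most $|k|$ values, so Theorem \ref{dich}
applies.

(b) Let $\theta_1$ and $\theta_1+n\alpha$ be discontinuities, and suppose that
the gap $\nu$ is closed. Then $f$ is exceptional, at an energy $E$ with
$N(E)=\nu$. Every discontinuity of $f$ is one of the points $\beta_i$. By
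\eqref{inv}, the equation $H_{\theta_1}u=Eu$ has a nonzero solution that
vanishes at the sites $0$ and $n$. For $k<0$ reflection gives the same
conclusion.

If $n=1$, then $R_E$ maps integers to integers. So does every $F_\theta$, and
\eqref{rot} makes $N(E)$ an integer, whereas $\nu$ is irrational. If $n\ge2$
and the operator is \eqref{D}, then $E$ is an eigenvalue of the restriction of
$H_{\theta_1}$ to the sites $1,\dots,n-1$. Distinct labels have distinct
energies, so at most $n-1$ of them are closed.

(c) There are countably many labels, and for each of them finitely many choices
of $v_0,\dots,v_{k-1}$ from the given set. Apply Lemma \ref{rigid} and Theorem
\ref{dich}.

(d) Here $f$ takes infinitely many values. Let $x$ be an invariant profile at
the energy $E$. Then $L<0$ and $E\in\mathcal G_\nu$. Since $f$ is continuous at
$-n\alpha$ for $n\ge1$, the first inequality in \eqref{jump} is an equality at
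these points. Using \eqref{dist} as an upper bound, we obtain
\[
J(0)\le J(-n\alpha)\exp\Big(Ck+\sum_{i=1}^n\phi(-i\alpha)\Big)\longrightarrow0 .
\]
Thus $J(0)=0$, and so $x(0)=0$. The solution of $H_0u=Eu$ with angle $x(0)$
therefore vanishes at the origin. By \eqref{der},
\[
r_{-n}^2=r_0^2\exp\sum_{i=1}^n\phi(-i\alpha),
\]
which decays exponentially. Hence $E$ is an eigenvalue of the left half of
$H^D$. Reflection gives the right half when $k<0$.

For energies in $\mathcal G_\nu$, let $u_\pm$ be the solutions that decay at
$\pm\infty$. The diagonal Green function of $H_0$ at the origin is
$u_-(0)u_+(0)$ divided by their Wronskian, which is nonzero. It vanishes
exactly at the eigenvalues of $H^D$, and it is strictly increasing on
$\mathcal G_\nu$. So there is only one such eigenvalue. It is simple, because
$u_-(0)$ and $u_+(0)$ cannot both vanish. The last claim of (d) follows from
(a) and the gap labelling theorem.

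Finally, if $\Sigma$ contained an interval, then $N$ would be continuous and
strictly increasing on it. The labels are dense, so infinitely many gaps would
be closed. There are no isolated points because $N$ is continuous.
\end{proof}

\begin{remark}
Parts (a) and (d) apply to the sawtooth $f(\theta)=\lambda\theta$ for every
$\lambda>0$. The Sturmian function $\lambda\chi_{[1-\alpha,1)}$ falls under (b)
with $n=1$. For \eqref{D} this is the theorem of \cite{BBL}, and for \eqref{K}
it gives a Kronig--Penney version. By (c), for every $\alpha$ and $\lambda>0$
the circle map potential $\lambda\chi_{[1-\beta,1)}$ has Cantor spectrum for
all but countably many $\beta$.
\end{remark}

The example below shows that some exception for step functions is necessary,
and that the bound in (b) is attained for $n=2$. It uses the transparency of a
dimer, familiar from \cite{DWP}.

\begin{example}
Take \eqref{D} with $0<\alpha<\frac12$ and
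\[
f=\lambda\chi_{[1-2\alpha,1)},\qquad\lambda=-2\cos\pi\tau,\qquad\tfrac12<\tau<1 .
\]
A phase in $[1-2\alpha,1-\alpha)$ is followed by one in $[1-\alpha,1)$. The
lattice therefore splits into blocks of two kinds. There are pairs of sites
with potential $\lambda$, of density $\alpha$, and single sites with potential
$0$, of density $1-2\alpha$.

At $E=\lambda$ a pair acts on angles by $\xi\mapsto\xi-1$. A single site acts
by an elliptic map, which becomes $\xi\mapsto\xi-\tau$ after a change of angle
commuting with integer translations. In the new coordinate both blocks are
translations, and
\[
N(\lambda)=\alpha+(1-2\alpha)\tau .
\]
Fix $E>\lambda$. By Lemma \ref{basic} and compactness, each of the four
products of two blocks lies below its value at $E=\lambda$ by a fixed positive
amount. Hence $N(E)>N(\lambda)$. In the same way $N(E)<N(\lambda)$ for
$E<\lambda$.

So the gap $j-k\alpha$ is closed whenever
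\[
\alpha+(1-2\alpha)\tau=j-k\alpha .
\]
For each label in $(\frac12,1-\alpha)$ there is a coupling that solves this
equation. At that coupling the chosen gap is closed, and by (b) all the others
are open.
\end{example}

\section{Conclusion}

We have shown that a bounded monotone quasiperiodic potential opens the gap
$j-k\alpha$ unless it is a step function whose jumps all lie at the zeros of a
single continuous family of solutions. For sampling functions that are
continuous on $[0,1)$, this settles the Dry Ten Martini problem for the lattice
operator at every coupling and every irrational frequency. The gap is found by
prescribing a winding number in the phase, and the energy that results is the
one defect eigenvalue of that gap.

Several questions remain. A jump of $f$ at a point $\beta\notin\ZM+\alpha\ZM$
enlarges the group of possible labels, and we have not decided which of the
additional labels occur. We have also left aside the integer labels of
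\eqref{K}. We proved that a closed gap forces $f$ to be exceptional, but we
have the converse only in the example. Finally, it would be interesting to find
the rate at which the gaps shrink as $|k|$ grows, particularly at small
coupling.

\end{document}
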